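\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\def\calA{\mathcal{A}}
\def\calF{\mathcal{F}}
\def\calT{\mathcal{T}}
\def\tO{\widetilde{O}}
\def\Ex{\mathbb{E}}

\title{An Optimal Algorithm for Computing Many Faces\\ in Segment Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n$ line segments and $m$ points in the plane, we want to report those faces of the segment arrangement in which some point lies. Wang [SoCG 2026] solved the special case of lines in optimal $O(m^{2/3}n^{2/3}+(m+n)\log n)$ time and left the segment case open. We obtain the same bound for segments, for all $m$ and $n$, with a Las Vegas algorithm. In particular, a single face is computed in $O(n\log n)$ expected time, where the best previous bound was $O(n\alpha(n)\log n)$. We also give a deterministic algorithm of $O(m^{2/3}n^{2/3}+(m+n)\log^2 n)$ time. Along the way we prove that $m$ faces have $O(m^{2/3}n^{2/3}+n\alpha(n))$ edges. This is tight, and it removes the term $n\log m$ from the bound of Aronov, Edelsbrunner, Guibas, and Sharir (1992).
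\end{abstract}

{\em Keywords:} Many faces, single face, segment arrangements, red-blue merge, planar separators

\section{Introduction}
Let $\calA(S)$ be the arrangement of a set $S$ of $n$ segments, and let $P$ be a set of $m$ points. A face of $\calA(S)$ is {\em non-empty} if some point of $P$ lies in it. The task is to report each non-empty face once. Lines are a special case, since they can be clipped to a large box. Segments are harder, because a face can wind around their endpoints and can have holes.

\paragraph{Previous work.}
For lines, a series of improvements~\cite{EGS,Aga,AMS,W23} ended with the deterministic $O(m^{2/3}n^{2/3}+(m+n)\log n)$ time algorithm of Wang~\cite{W26}, which builds on the decision tree technique of Chan and Zheng~\cite{CZ}. Wang also proved a matching lower bound. He asked whether his techniques extend to segments, and pointed out that the dual half of his algorithm has no counterpart for them.

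For segments, the algorithms of~\cite{EGS,Aga} were improved by Agarwal, Matou\v{s}ek, and Schwarzkopf~\cite{AMS}, who achieved $O(m^{2/3}n^{2/3}\log^2 n+(n\alpha(n)+n\log m+m)\log n)$ expected time. Here $\alpha$ is the inverse Ackermann function. Wang~\cite{W23} gave the deterministic bound $O(m^{2/3}n^{2/3}\log n+\tau(n\alpha^2(n)+n\log m+m)\log n)$, with $\tau=\min\{\log m,\log(n/\sqrt m)\}$. Even the case $m=1$ was unsettled: the best bounds were $O(n\alpha(n)\log n)$ expected time~\cite{CEGSS} and $O(n\alpha^2(n)\log n)$ deterministic time~\cite{AGR}. So was the size of the output, which was known to be $O(m^{2/3}n^{2/3}+n\alpha(n)+n\log m)$~\cite{AEGS} and, in the worst case, $\Omega(m^{2/3}n^{2/3}+n\alpha(n))$~\cite{EGS,WS}.

\paragraph{Our result.}
We prove the following for arrangements of segments.
\begin{itemize}
\item The non-empty faces can be computed in $O(m^{2/3}n^{2/3}+(m+n)\log n)$ expected time (Theorem~\ref{thm:main}). This is optimal for all $m$ and $n$, including $m=1$.
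\item They can be computed deterministically in $O(m^{2/3}n^{2/3}+(m+n)\log^2 n)$ time (Theorem~\ref{thm:det}). This is optimal for $\sqrt n\log^3 n\le m\le n^2/\log^6 n$, and it is $O(n^{4/3})$ for $m=n$.
\item Any $m$ faces have $O(m^{2/3}n^{2/3}+n\alpha(n))$ edges (Theorem~\ref{thm:comb}). This is tight.
\end{itemize}
We do not know how to obtain the first bound deterministically for all $m$.

Our main idea is to cut off the ends of the segments. A face is non-convex only at segment endpoints. We choose a small set of obstacles outside the faces we want, and cut each segment where it first and last meets an obstacle. The middle parts, or {\em trunks}, create few reflex corners and behave much like lines. The ends, or {\em tips}, are confined to small subproblems. We use Wang's algorithm for lines as a black box. We combine partial results by a version of the red-blue merge of Edelsbrunner, Guibas, and Sharir~\cite{EGS} that pays logarithmic time per convex chain but only constant time per edge.

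\paragraph{Related work.}
Hershberger~\cite{Her} removed the factor $\alpha(n)$ for lower envelopes of segments by a different method, which groups the segments with an interval tree. Agarwal, Aronov, and Sharir~\cite{AAS} bounded the complexity of many faces of pseudo-segments by $O(m^{2/3}n^{2/3}+n\log^2 n)$. Har-Peled~\cite{HP} studied faces in overlays of many arrangements.

\paragraph{Outline.}
Section~\ref{sec:pre} collects our tools. Section~\ref{sec:comb} proves the combinatorial bound, and Section~\ref{sec:merge} describes the merge. Section~\ref{sec:det} gives the deterministic algorithm. Section~\ref{sec:few} gives a second algorithm, which is optimal for few points. Section~\ref{sec:combine} combines the two.

\section{Preliminaries}\label{sec:pre}
We work on the real RAM. We write $\log x$ for $\log_2\max\{x,2\}$, and $\tO$ hides powers of $\log n$. We often use the inequality $m^{2/3}n^{2/3}\le m^2+n$. If $m\ge n^2$, then building $\calA(S)$ and locating the points takes $O(m\log n)$ time, so all our algorithms may assume $m<n^2$.

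Every instance is enclosed in a box whose sides count as segments, and a subproblem gets a larger box of its own. For a set $E$ of segments, $\calF(E)$ is the union of the open non-empty faces of $\calA(E)$. An {\em edge} of a face is a maximal straight part of its boundary walk. A corner is {\em reflex} if its angle exceeds $\pi$. A reflex corner can occur only at an endpoint that is not interior to another segment.

We assume that the input is in general position. The segments we create may end on other segments. When a subroutine needs general position, we symbolically prolong the segments before perturbing them, so that no gap opens, and undo this afterwards. Polygon boundaries that touch are separated symbolically.

\paragraph{Known results.}
\begin{itemize}
\item[(T1)] The non-empty faces for $n$ lines and $m$ points have $O(m^{2/3}n^{2/3}+n)$ edges~\cite{CEGSW} and can be computed in $O(m^{2/3}n^{2/3}+(m+n)\log n)$ time~\cite{W26}. The faces met by one further line have $O(n)$ edges and can be computed in $O(n\log n)$ time~\cite{W22}.
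\item[(T2)] Let $t$ sets of at most $n$ points have pairwise disjoint convex hulls, stored in persistent balanced trees. A tree for the lower or upper hull of their union can be computed in $O(t\log n)$ time~\cite{W23}. The intersections of a convex and a concave $x$-monotone chain are dual to inner common tangents and can be found in $O(\log n)$ time~\cite{GHS}.
\item[(T3)] A polygonal domain with $N$ vertices and $h$ holes can be preprocessed in $O(N+h^2\log^{O(1)}h)$ time for ray shooting in $O(\log N)$ time~\cite{CW}.
\item[(T4)] In an $N$-vertex planar graph with nonnegative vertex weights of sum $1$, one can find in $O(N\log N)$ time $O(\sqrt{N/\varepsilon})$ vertices whose removal leaves components of weight at most $\varepsilon$~\cite{LT}.
\item[(T5)] For $k$ lines and $r\le k$, a {\em hierarchical $(1/r)$-cutting} is a tree of $O(r^2)$ triangles, of bounded degree and height $O(\log r)$. Its root is the plane, each triangle is partitioned by its children, and each leaf is crossed by at most $k/r$ lines. The lists of lines crossing the triangles have total size $O(kr)$, and everything can be computed in $O(kr)$ time~\cite{Cha}.
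\item[(T6)] Walk around one boundary component of a face and record the segment of each edge. After the symbol of each segment is split into at most four symbols, the record has no equal neighbors and no subsequence $ababa$~\cite{GSS}. Such a sequence on $k$ symbols has length $O(k\alpha(k))$~\cite{HS}.
\end{itemize}

\paragraph{Random sampling.}
A {\em $p$-sample} $R$ of $S$ contains each segment independently with probability $p$. Only $n^{O(1)}$ subsets of $S$ consist of the members crossing some segment. By a union bound, $R$ therefore has the {\em net property} with probability $1-O(n^{-2})$: any segment that crosses no member of $R$ crosses $O(p^{-1}\log n)$ members of $S$.

Fix another set $S_0$ of segments, possibly empty. Let $\calT(R)$ be the vertical decomposition of $\calF(S_0\cup R)$ into trapezoids. Let $w(\Delta)$ be the number of segments of $S$ meeting the interior of a trapezoid $\Delta$. The next lemma is a form of the bounds in~\cite{CS,AMS}. It also holds when $\calT(R)$ decomposes all faces.

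\begin{lemma}\label{lem:sample}
Let $R$ be a $p$-sample and $R'$ a $(p/2)$-sample. Let $u\ge0$ be a function on trapezoids, and let $\varphi\ge 0$ be nondecreasing with $\varphi(2x)=O(\varphi(x))$. Then
\[
\Ex\sum_{\Delta\in\calT(R)}u(\Delta)\,\varphi(w(\Delta))=O(\varphi(1/p))\cdot\Ex\sum_{\Delta\in\calT(R')}u(\Delta).
\]
\end{lemma}
\begin{proof}
A trapezoid $\Delta$ is in $\calT(R)$ exactly when its at most four defining segments are present, its $w=w(\Delta)$ conflicting segments are absent, and its face is non-empty. Given the first two conditions, deleting segments cannot destroy the third. Since $1-p\le(1-p/2)^2$, we get $\Pr[\Delta\in\calT(R)]\le16e^{-pw/2}\Pr[\Delta\in\calT(R')]$. Finally, $\varphi(w)e^{-pw/2}=O(\varphi(1/p))$.
\end{proof}

\section{The combinatorial complexity of many faces}\label{sec:comb}
Fix $m$ faces of $\calA(S)$. As $m=O(n^2)$, we have $m=O(m^{2/3}n^{2/3})$. In each of these faces $F$, draw a tree with one leaf on every edge of $F$ and thicken it to a simple polygon $T_F$. We can arrange that the polygons are pairwise disjoint, and that $T_F$ meets the segments only in one short subsegment of each edge of $F$. Let $W$ be the free space among the polygons, inside a second, larger box. We cut $W$ by a variant of the corridor decomposition~\cite{KMM}.

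\begin{lemma}\label{lem:doors}
There is a set $D$ of $O(m)$ vertical segments in $W$, called doors, such that each component of $W\setminus D$ touches $O(1)$ polygons.
\end{lemma}
\begin{proof}
Assume $m\ge2$. The dual graph of the vertical decomposition of $W$ is connected, has degree at most four, and has $m$ independent cycles. Repeatedly delete its leaves. What remains has $O(m)$ nodes of degree at least three. Let $D$ consist of the walls of these trapezoids. Any other component of $W\setminus D$ is a tree of trapezoids bordering at most two doors. It is simply connected, so the rest of its boundary consists of at most two arcs, each on one polygon or on the box.
\end{proof}

The {\em trunk} of $s\in S$ is the smallest subsegment containing $s\cap D$. The at most two remaining parts of $s$ are its {\em tips}. On each short subsegment where $T_F$ meets a segment, pick a {\em contact} point whose $x$-coordinate is not that of a door. Thus every edge of $F$ has exactly one contact.

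The interior of $T_F$ lies in a single face of the arrangement of the doors and trunks. Trunks end on doors, so this arrangement has reflex corners only at endpoints of doors. Vertical walls from these corners cut the faces containing the polygons $T_F$ into $O(m)$ convex polygons. Call an edge of one of these convex polygons a {\em side} if it lies on a trunk. Every contact lies on a tip or on a side. Let $e_F$ be the number of segments whose tips have a contact with $T_F$, and let $t_F$ be the number of sides that have one.

\begin{lemma}\label{lem:inc}
$\sum_F e_F=O(n)$ and $\sum_F t_F=O(m^{2/3}n^{2/3}+n)$.
\end{lemma}
\begin{proof}
A tip avoids $D$, so it touches $O(1)$ polygons by Lemma~\ref{lem:doors}. This gives the first bound.

We count the sides by the crossing number method~\cite{Sze,DP}. Put a vertex in each convex polygon. For each trunk, and separately above and below it, join the vertices of consecutive polygons having a side on it. Draw such an arc along the trunk, with straight spokes inside the two polygons. There are at least as many arcs as sides, minus $O(n)$. Two convex polygons with disjoint interiors have $O(1)$ common tangents containing an edge of each, so the multiplicities are bounded. Arcs cross only near intersections of trunks, so there are $O(n^2)$ crossings. By the crossing lemma there are $O(m^{2/3}n^{2/3}+m+n)$ sides.

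Shorten each side slightly and push it slightly into its convex polygon, retracting the polygons $T_F$ accordingly. The sides are now pairwise disjoint, and they touch the polygons $T_F$ without crossing them. The bipartite graph of touching pairs is thus planar, and the second bound follows.
\end{proof}

\begin{theorem}\label{thm:comb}
Any $m$ faces in an arrangement of $n$ segments have $O(m^{2/3}n^{2/3}+n\alpha(n))$ edges. If they have $\rho$ reflex corners in total, then they also have $O(m^{2/3}n^{2/3}+n+\rho\log n)$ edges.
\end{theorem}
\begin{proof}
A segment appears on at most one boundary component of a given face $F$. Consider one component, with its shares $e$ and $t$ of $e_F$ and $t_F$, and take its sequence from (T6).

Color an entry red if its contact is on a tip. Otherwise color it blue and label it with the side containing its contact. After equal neighbors are merged, the red subsequence has length $O(e\alpha(n))$. The blue labels contain no $abab$. Indeed, the contacts occur around $T_F$ in the same cyclic order as along the boundary component, and two disjoint arcs outside a disk cannot touch it alternately. After equal neighbors are merged, the blue subsequence therefore has length at most $2t$.

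As in~\cite{HP}, cut the whole sequence wherever a red symbol or blue label differs from the previous one of its color. Each resulting stretch involves at most two segments, so it has length $O(1)$. The component thus has $O(e\alpha(n)+t)$ edges, and Lemma~\ref{lem:inc} gives the first bound.

For the second bound, suppose that the component has $\rho'$ reflex corners. It splits into $O(1+\rho')$ convex $x$-monotone chains, and the symbols within a chain are distinct. We use the standard fact (cf.~\cite{HS}) that an $ababa$-free sequence on $k$ symbols, made of $b$ blocks of distinct symbols, has length at most $4k+b\lceil\log_2 b\rceil$. To see it, halve the list of blocks and suppose that $g$ symbols occur in both halves. Restricted to these symbols, each half is $abab$-free and has equal neighbors only at block boundaries. So these symbols occur at most $4g+b$ times. The other symbols are handled by induction on the halves.

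Hence the component has $O(e+t+\rho'\log n)$ edges. Lemma~\ref{lem:inc} completes the proof.
\end{proof}

\section{Merging regions}\label{sec:merge}
A {\em region} is a bounded open set with polygonal boundary. An edge with the region on both sides is counted twice. For a generic choice of the $x$-axis, the boundary splits into $x$-monotone {\em chains} without interior reflex corners. A chain is a convex {\em floor} if the region is above it, and a concave {\em ceiling} otherwise. A region with $\rho$ reflex corners and $f$ components has $O(\rho+f)$ chains.

To {\em merge} two regions is to compute the non-empty components of their intersection. A reflex corner of the result lies at a reflex corner of one of the inputs. The sweep below follows~\cite{EGS}, whose scouts correspond to our watching intervals. The difference is that it does not stop at the inner vertices of chains.

\begin{lemma}\label{lem:merge}
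Let regions $G_1$ and $G_2$ have $N$ edges and $\kappa$ chains in total. Their merge has at most $N+O(\kappa+m)$ edges and can be computed in $O(N+(\kappa+m)\log(N+m))$ time.
\end{lemma}
\begin{proof}
Call the endpoints of chains and the points of $P$ {\em sites}. Extend vertical walls up and down from each site as far as they stay in $G_1\cap G_2$. The walls cut $G_1\cap G_2$ into convex pieces. Each piece of a non-empty component has a site on its left or right side. We describe a left-to-right sweep that finds the $O(\kappa+m)$ pieces with a site on their left side. We run its mirror image first, and add the leftmost points of the pieces found to the sites. The left-to-right sweep then finds all the pieces we need.

The sweep line meets $G_i$ in {\em $G_i$-intervals}, and it meets the pieces under construction in {\em active intervals}. An active interval {\em watches} the ceiling of the $G_i$-interval containing it if it is the highest active interval there. It watches the floor if it is the lowest. An unwatched ceiling or floor is separated from it by another active interval. Thus an active interval extends from the highest of its at most two watched floors to the lowest of its at most two watched ceilings. No chain is watched by two intervals at once.

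The events are the sites and the points where an active interval vanishes. At a site, we end the active intervals that touch it and activate the intervals of $G_1\cap G_2$ that touch it on the right. At any event, apart from the intervals that begin or end, only the nearest active intervals above and below can change their watched chains. Call a maximal time span in which an active interval keeps its watched chains a {\em period}. There are $O(\kappa+m)$ periods.

When a period begins, we use (T2) to find the first $x$-coordinate at which a watched floor meets a watched ceiling or a watched chain ends. In the former case we schedule a vanishing event, which is cancelled if the period ends earlier. Up to this coordinate the area between the watched chains is convex, so we can draw a straight {\em guide} through it. We keep the active intervals in a balanced tree that is searched by constant-time comparisons with the guides. We keep the $G_1$-intervals and the $G_2$-intervals in the same way. The intervals near an event, and their watched chains, are then found by $O(1)$ searches in these trees and in chains. So an event takes $O(\log(N+m))$ time.

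After the sweep, we cut the watched chains of each period to its $x$-range by binary search. We compute the lower envelope of its ceilings and the upper envelope of its floors by linear scans. These envelopes are concave and convex respectively, so each scanned edge contributes at most one edge. Since a chain is watched by one interval at a time, at most $N+O(\kappa+m)$ edges are scanned in total. Finally we join the pieces along the walls and keep the non-empty components.
\end{proof}

Let $E$ be a set of subsegments of members of $S$. A {\em container} for $E$ is a region that contains $\calF(S)$ and is disjoint from $E$. For example, $\calF(E)$ is one. The merge of containers for $E_1$ and $E_2$ is a container for $E_1\cup E_2$. If $E_1\cup E_2$ covers $S$, then the merge is exactly $\calF(S)$.

We also need to assemble faces from trapezoids. Let $U$ be a union of faces of $\calA(R)$ that includes $\calF(R)$. Suppose that vertical walls cut $U$ into trapezoids with $O(1)$ neighbors each. Given a set $E$ of segments and a trapezoid $\Delta$, let $E_\Delta$ consist of the segments clipped to $\Delta$, and let $P_\Delta=P\cap\Delta$. The {\em local problem} of $\Delta$ asks for the faces of $\calA(E_\Delta)$ that contain a point of $P_\Delta$ or the exterior of $\Delta$. It is a many-faces problem with $|P_\Delta|+1$ points.

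\begin{lemma}\label{lem:local}
Let $k_\Delta=1+|E_\Delta|+|P_\Delta|$. From the solutions of the local problems, $\calF(R\cup E)$ can be computed in time linear in their total size plus $O(\sum_\Delta k_\Delta\log k_\Delta)$.
\end{lemma}
\begin{proof}
Sort the points where $E_\Delta$ meets the walls of $\Delta$. Place an auxiliary point in $\Delta$ next to each resulting interval. The local solution has $O(k_\Delta)$ chains. Merging it with $\Delta$, using $P_\Delta$ and the auxiliary points, gives the components of $\Delta\setminus E$ that are non-empty or border a wall. Every face of $\calF(R\cup E)$ consists of such components, joined through intervals of walls. We match the intervals on the two sides of each wall by scanning the sorted lists. We then search the resulting graph from the non-empty components and concatenate their boundaries.
\end{proof}

\section{The first algorithm: a deterministic solution}\label{sec:det}
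We start with notation that is used again in Section~\ref{sec:combine}. Cut the box into $2^h$ vertical slabs and build a segment tree on them, with the root at level $0$. A node $v$ has a slab $\sigma_v$ and the point set $P_v=P\cap\sigma_v$. A segment that ends on slab boundaries splits into {\em canonical pieces}, at most two per level. Let $L_v$ be the set of pieces stored at $v$. They act as lines inside $\sigma_v$, and cut its interior into convex {\em cells}.

At level $\ell$ we have $\sum_v|P_v|\le m$ and $\sum_v|L_v|\le2n$. Suppose that $|L_v|=O(n/2^\ell)$ for all nodes of the level, or that $|P_v|=O(m/2^\ell)$ for all of them. Then concavity gives
\begin{equation}\label{eq:decay}
\sum_{v\text{ at level }\ell}(|P_v||L_v|)^{2/3}=O(2^{-\ell/3}m^{2/3}n^{2/3}).
\end{equation}

Suppose that at each node $v$ we choose cells that cover the part of $\calF(S)$ inside $\sigma_v$. Let $G_\ell$ be the union of the chosen cells of level $\ell$, together with the open vertical intervals shared by two of them. Then $G_\ell$ is a container for the pieces of level $\ell$. It has $O(1)$ chains per chosen cell, and it is built by sorting the vertical edges of the cells.

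Let $G_\ell$ have $N_\ell$ edges. We merge $G_h,G_{h-1},\dots,G_0$ in this order. Suppose that all inputs and intermediate results have at most $\kappa$ chains. By Lemma~\ref{lem:merge}, the result after level $\ell$ has at most $\sum_{j\ge\ell}(N_j+O(\kappa+m))$ edges. The total time is therefore
\begin{equation}\label{eq:levels}
O\Big(\sum_{\ell=0}^h(\ell+1)N_\ell+h(h+\log n)(\kappa+m)\Big).
\end{equation}

\begin{theorem}\label{thm:det}
The non-empty faces for $n$ segments and $m$ points can be computed deterministically in $O(m^{2/3}n^{2/3}+(m+n)\log^2n)$ time.
\end{theorem}
\begin{proof}
Put slab boundaries through all endpoints. Then $h=O(\log n)$, and $|L_v|=O(n/2^\ell)$ at level $\ell$. At each node $v$, choose the cells that are non-empty or touch a boundary line of $\sigma_v$. By (T1) and~\eqref{eq:decay}, level $\ell$ takes $O(2^{-\ell/3}m^{2/3}n^{2/3}+(m+n)\log n)$ time, and $N_\ell=O(2^{-\ell/3}m^{2/3}n^{2/3}+m+n)$.

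With this choice, $G_\ell$ is a union of faces of the arrangement of the pieces of level $\ell$, including all the non-empty ones. So the result after level $\ell$ consists of the non-empty faces for the pieces of levels at least $\ell$. Those pieces of a single segment form at most two subsegments. Hence the result has $O(n)$ reflex corners, and $\kappa=O(m+n)$. The last result is $\calF(S)$, and~\eqref{eq:levels} gives the time bound.
\end{proof}

\section{The second algorithm: few points}\label{sec:few}
Fix a constant $a\ge5$ that is at least the exponent of the logarithm in (T3).

\begin{lemma}\label{lem:few}
The non-empty faces can be computed in $O(n\log n+m^2\log^an)$ expected time.
\end{lemma}

We prove the lemma in the rest of this section. If $m^2>n/\log^3n$, it follows from Theorem~\ref{thm:det}. So assume $m^2\le p_1n$, where $p_1=1/\log^3n$, and let $p_2=1/\log^2n$.

\paragraph{The tips.}
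Take a $p_1$-sample $R_1$ of $S$. Compute $U_1=\calF(R_1)$ by Theorem~\ref{thm:det}, and then its vertical decomposition. For $s\in S\setminus R_1$, a {\em tip} is now a component of $s\cap U_1$ that contains an endpoint of $s$. The {\em trunk} is the rest of $s$. We locate all endpoints and all points of $P$ in the decomposition, and trace the tips by walking through the trapezoids.

By Theorem~\ref{thm:comb}, a $(p_1/2)$-sample gives $O(m^2+p_1n\alpha(n))=O(p_1n\alpha(n))$ trapezoids in expectation. By Lemma~\ref{lem:sample}, the expected value of $\sum_\Delta w(\Delta)\log^2w(\Delta)$ is $O(n\alpha(n)(\log\log n)^2)$. This bounds the time for the walks. We solve the local problems for the tips by Theorem~\ref{thm:det}, in total time
\[
O\Big(\sum_\Delta\big((|P_\Delta|+1)^2+|P_\Delta|\log^2n+w(\Delta)\log^2w(\Delta)\big)\Big),
\]
whose expectation is $O(n\log n)$. Lemma~\ref{lem:local} then yields a container $G_1$ for $R_1$ and the tips. It has $O(n)$ chains and, by Theorem~\ref{thm:comb}, $O(n\alpha(n))$ edges.

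\paragraph{The trunks.}
Now regard $R_1$ as fixed. An endpoint of a trunk lies either outside the closure of $U_1$ or in the interior of a segment of $R_1$. So for {\em every} set $M$ of trunks, the reflex corners of $\calF(R_1\cup M)$ are at endpoints of $R_1$. By the second bound of Theorem~\ref{thm:comb}, this region has
\begin{equation}\label{eq:linear}
O(m^2+|M|+|R_1|\log n)
\end{equation}
edges. This is the step in which the factor $\alpha(n)$ disappears.

Take a $p_2$-sample $R_2$ of the trunks, and compute $U_2=\calF(R_1\cup R_2)$ and its vertical decomposition. Apply Lemma~\ref{lem:sample} to the trunks, with $S_0=R_1$. Since $\Ex|R_1|\log n=p_2n$, the bound~\eqref{eq:linear} gives
\[
\Ex\sum_\Delta w(\Delta)=O(n),\qquad \Ex\sum_\Delta w(\Delta)\log^2w(\Delta)=O(n(\log\log n)^2).
\]

We can therefore afford $O(\log n)$ time for each crossing of a trunk with a trapezoid. Shrink the faces of $U_2$ symbolically. The components of the complement are then polygonal domains. Each of their holes is bounded by the outer boundary of a non-empty face, so there are at most $m$ holes. We preprocess these domains by (T3). We trace each trunk by walking while it is in $U_2$, and by a ray shooting query and a point location whenever it is outside. This takes $O(n\log n+m^2\log^an)$ expected time.

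We solve the local problems as before and apply Lemma~\ref{lem:local}. This gives a container $G_2$ for the trunks, with $O(n)$ chains and $O(n\alpha(n))$ edges. Merging $G_1$ and $G_2$ yields $\calF(S)$ in $O(n\log n)$ time. This proves Lemma~\ref{lem:few}.

\section{Combining the two algorithms}\label{sec:combine}
The main task is to handle the value of $m$ at which $m^{2/3}n^{2/3}$ equals $n\log n$. Section~\ref{sec:general} reduces all larger values to this one.

\begin{lemma}\label{lem:critical}
For at most $n$ segments and $m\le\sqrt n\log^{3/2}n$ points, the non-empty faces can be computed in $O(n\log n)$ expected time.
\end{lemma}

Let $B=2^h$ be the least power of two with $B\ge\log^{a+3}n$, so that $h=O(\log\log n)$. Let $p=B^{-3}$. We may assume $m\ge B$, as otherwise Lemma~\ref{lem:few} applies.

With $B$ slabs, the leaves of the segment tree have so few points that Lemma~\ref{lem:few} handles them. The difficulty is that we cannot spend $O(n\log n)$ time on each of the $h$ levels. We first arrange that only $\tO(\sqrt n)$ cells need to be chosen. We then let all levels share a single round of point location.

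We will take two $p$-samples, and we assume that both have size $O(pn)$ and have the net property. This fails with probability $O(1/n)$. Correctness does not depend on it, and if one of the resulting size bounds is exceeded, we switch to Theorem~\ref{thm:det}.

The following lemma is used twice.

\begin{lemma}\label{lem:zones}
Let the box be partitioned into closed polygonal zones. Let $E$ be a set of $O(n)$ subsegments of members of $S$, each assigned to a zone whose interior contains its relative interior. Let $m_Z$ be $|P\cap Z|$ plus the number of edges of zone $Z$. If $\sum_Zm_Z^2=O(n/\log^an)$, then a container for $E$ with $O(n\alpha(n))$ edges and $O(n)$ chains can be computed in $O(n\log n)$ expected time.
\end{lemma}
\begin{proof}
Let $E_Z$ be the set of segments assigned to $Z$. Apply Lemma~\ref{lem:few} to $E_Z$, with the points of $P\cap Z$ and one point just outside each edge of $Z$. The resulting region $G_Z$ includes the exterior of $Z$, and all points of $\partial Z$ that are not on $E_Z$. A point of $\calF(S)$ in $Z$ is joined, by a path in $Z$ avoiding $S$, to a point of $P$ or of $\partial Z$. So $G_Z$ is a container for $E_Z$.

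Hence $\bigcap_ZG_Z$ is a container for $E$. Apart from the boxes, the edges of $G_Z$ lie in $Z$, which is exterior to the other zones. So the boundary of the intersection is just the union of these edges, and no merge is needed. The bounds follow from Lemma~\ref{lem:few} and Theorem~\ref{thm:comb}.
\end{proof}

\subsection{Cutting off the tips}
Take a $p$-sample $R$ of $S$ and compute $U=\calF(R)$ by Theorem~\ref{thm:det}. By Theorem~\ref{thm:comb}, it has $O(p^{2/3}n\log n)=O(n\log n/B^2)$ edges. Triangulate the box with $O(n\log n/B^2)$ triangles, so that $\partial U$ is covered by triangle edges and each triangle contains at most one point of $P$.

Apply (T4) to the dual graph, with weight $1/m$ for each point and $\varepsilon=1/B$. Let $D$ be the set of edges of the removed triangles. Then
\[
|D|^2=O(n\log n/B)=O(n/\log^an).
\]
The zones are the removed triangles and the unions of the remaining components. Each zone has at most $m/B$ points, and the zones have $O(|D|)$ edges in total.

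For $s\in S\setminus R$, let the {\em trunk} be the smallest subsegment containing $s\cap D$, and let the {\em tips} be the remaining parts. We find them in $O(n\log n)$ time by applying (T3) to the zones. Since $\sum_Zm_Z^2=O(m^2/B+|D|^2)=O(n/\log^an)$, Lemma~\ref{lem:zones} gives a container $G_{\rm tip}$ for the tips.

Let $D_{\rm out}$ consist of the edges of $D$ whose relative interiors avoid the closure of $U$. Any other edge of $D$ lies in $U$ or on its boundary, so it crosses no member of $R$. By the net property it crosses $\tO(1)$ members of $S$. Thus {\em all but $\tO(\sqrt n)$ endpoints of trunks lie on $D_{\rm out}$}.

\subsection{Slabs and gates}
Take a $p$-sample $R'$ of the trunks and compute $U'=\calF(D_{\rm out}\cup R')$ by Theorem~\ref{thm:det}. Since $D_{\rm out}$ avoids $U\supseteq\calF(S)$, we have $U'\supseteq\calF(S)$. The reflex corners of $U'$ are at endpoints of $D_{\rm out}$ or at endpoints of trunks that are not on $D_{\rm out}$. There are $\tO(\sqrt n)$ of these, so $U'$ can be cut into $\tO(\sqrt n)$ convex polygons.

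Cut the box into $B$ slabs with $O(m/B)$ points each. A {\em gate} is a component of the intersection of $U'$ with a slab boundary. A line meets a convex polygon in one interval, so there are $\tO(\sqrt n)$ gates. We find them by scanning the edges of $U'$ once for each slab boundary. A gate crosses no member of $R'$, so it crosses $\tO(1)$ trunks.

Cut each trunk outside $R'$ at the first and last slab boundary it meets. This leaves at most two {\em stubs}, each within one slab, and a middle part. Lemma~\ref{lem:zones}, with the slabs as zones, gives a container $G_{\rm stub}$ for the stubs. We split the middle parts into canonical pieces as in Section~\ref{sec:det}. A piece is {\em bad} if it has an endpoint in a gate. There are $\tO(\sqrt n)$ bad pieces, and we exclude them from the sets $L_v$.

At a node $v$, choose the cells that contain a point of $P_v$ or touch the midpoint of a gate on a boundary line of $\sigma_v$. These cells cover the part of $\calF(S)$ inside $\sigma_v$. Indeed, each component of that part contains a point of $P_v$ or reaches a gate. No piece of $L_v$ ends in a gate, so the whole gate borders a single cell.

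\subsection{Solving the subproblems on lines}
We use the dual algorithm of~\cite{W23,W26}, with one cutting shared by all nodes. A shared cutting is too coarse to preserve the decay in~\eqref{eq:decay}. We therefore refine it at each node, and bound the cost by counting vertices of the dual arrangement, in the spirit of~\cite{Cha}.

\begin{lemma}\label{lem:lines}
The bad pieces, and the chosen cells of all nodes, can be computed in $O(n\log n)$ expected time.
\end{lemma}
\begin{proof}
A star denotes point-line duality, and the dual of a piece is the dual of its supporting line. Let $Q$ consist of $P$ and the endpoints and midpoints of the gates. Pad $Q$ so that $|Q|=\lambda\sqrt n$, where $B\le\lambda=\tO(1)$. Note that $\lambda\ge\log^4n$.

\paragraph{Shared preprocessing.}
Build a hierarchical $(1/r)$-cutting of $Q^*$ with $r=\sqrt n/\lambda^7$. Each leaf is crossed by at most $c=\lambda^8$ lines, and the crossing lists have total size $O(|Q|r)=O(n/\lambda^6)$. Sort the dual points of the trunks by $x$-coordinate and locate them in the leaves. This takes $O(n\log n)$ time, and it is done only once.

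The gate endpoints on one slab boundary are dual to parallel lines. Those crossing a given leaf form a range in their sorted order. We find these ranges for all leaves and boundaries in $O(r^2B\log n)=O(n)$ time. A binary search in one range then decides whether an endpoint of a piece is in a gate. So the bad pieces are found in $O(nh\log c)$ time.

\paragraph{Refining the leaves.}
Fix a node $v$ and write $L=L_v$. Let $Y$ be either $P_v$ or the set of gate midpoints on one boundary line of $\sigma_v$. We treat these three sets separately. Let $\chi$ be the number of crossing pairs in $Y^*$. Then $\chi\le|P_v|^2\le n\log^3n$ in the first case, and $\chi=0$ in the other two.

Take a $q$-sample of $Y^*$ with $q=\lambda^{-5}$. Inside each leaf, build the vertical decomposition of the sampled lines, and call its trapezoids {\em subcells}. Their expected number is
\[
O(r^2+q|Q|r+q^2\chi)=O(n\log^3n/\lambda^{10}).
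\]
Let $c_\gamma$ be the number of lines of $Y^*$ crossing subcell $\gamma$. Lemma~\ref{lem:sample}, applied in each leaf, gives
\begin{equation}\label{eq:moment}
\Ex\sum_\gamma c_\gamma^2=O\big(q^{-2}(r^2+q|Q|r+q^2\chi)\big)=O(\chi+n/\lambda).
\end{equation}

Locate each point of $L^*$ in the subcells of its leaf, in $O(\log c)$ time. Split the points of each subcell, in $x$-order, into {\em groups} of $c^2$ points and one smaller group. The groups have pairwise disjoint convex hulls.

Consider the pairs consisting of a line of $Y^*$ and a subcell or group in a leaf that the line crosses. Each leaf is crossed by at most $c$ lines, so the expected number of pairs is $O(c\cdot n\log^3n/\lambda^{10}+|L|/c)$. Spending $O(\log n)$ time on each pair, subcell, and group thus costs $O(n/\lambda+|L|)$. In particular, we can find the lines crossing each subcell by brute force. We compute the convex hull of each group in linear time. Going bottom-up with (T2), we then compute the convex hull of the points of $L^*$ in every triangle of the cutting.

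\paragraph{Solving the groups.}
For each group $g$ in a subcell $\gamma$, apply (T1) to the lines dual to $g$ and the $c_\gamma$ points of $Y$ whose duals cross $\gamma$. Store the floor and the ceiling of each resulting face in trees. A sweep matches the points to their faces in $O(\log^2c)$ time per point. Apart from $O(\log n)$ time per pair, the group costs $O((|g|c_\gamma)^{2/3}+|g|\log c)$.

If $|g|=c^2$, then $(|g|c_\gamma)^{2/3}\le|g|$. Each subcell has only one smaller group. By H\"older's inequality, the terms $(|g|c_\gamma)^{2/3}$ of the smaller groups sum to at most $|L|^{2/3}(\sum_\gamma c_\gamma^2)^{1/3}$. By~\eqref{eq:moment} and concavity, the expectation of this is $O(|L|^{2/3}\chi^{1/3}+|L|+n/\lambda)$.

\paragraph{Assembling the cells.}
Fix $y\in Y$. The set $L^*$ is partitioned by the maximal triangles of the cutting that $y^*$ does not cross, and the groups in the leaves that it crosses. For each group whose subcell is crossed by $y^*$, retain only the lines bounding the face of $y$ in that group. Split them into its floor and its ceiling. Discarding the other lines does not change the face of $y$ in the arrangement of $L$.

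Every set now lies on one side of $y^*$, and the sets have disjoint convex hulls. So (T2) gives trees for the upper envelope of the retained lines below $y$ and the lower envelope of those above $y$. This takes $O(\log n)$ time per set. Over all $y$, the number of sets is $O(|Q|r)$ plus at most twice the number of pairs.

From the two trees we find the leftmost corner of the cell of $y$, with its incident edges, in $O(\log n)$ time. We use it to remove duplicates, and we list each distinct cell once. By (T1), these cells have $O((|P_v||L|)^{2/3}+|L|+|Y|)$ edges.

Node $v$ thus takes $O((|P_v||L_v|)^{2/3}+|L_v|\log\log n+n/\lambda)$ expected time. There are fewer than $2B\le2\lambda$ nodes. By~\eqref{eq:decay}, the total is $O(m^{2/3}n^{2/3}+nh\log\log n+n)=O(n\log n)$.
\end{proof}

\subsection{Putting it all together}
Form the regions $G_\ell$ from the chosen cells, as in Section~\ref{sec:det}. Only $\tO(\sqrt n)$ cells are chosen in all. So these regions, and all their merges, have $\tO(\sqrt n)$ reflex corners and chains. Also $N_\ell=O(2^{-\ell/3}n\log n+n)$. By~\eqref{eq:levels}, merging them takes $O(n\log n+nh^2)=O(n\log n)$ time. The result is a container $G_{\rm long}$, with $O(n\log n)$ edges, for all canonical pieces that are not bad.

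There remain $R$, $R'$, and the bad pieces. These are $O(pn)$ segments, and Theorem~\ref{thm:det} gives a container $G_{\rm rest}$ for them in $O(n)$ time.

The containers $G_{\rm tip}$, $G_{\rm stub}$, $G_{\rm long}$, and $G_{\rm rest}$ together account for all of $S$. Each has $O(n\log n)$ edges and $O(n)$ chains. Three applications of Lemma~\ref{lem:merge} therefore produce $\calF(S)$ in $O(n\log n)$ time. This proves Lemma~\ref{lem:critical}.

\subsection{The general case and the lower bound}\label{sec:general}

\begin{theorem}\label{thm:main}
The non-empty faces for $n$ segments and $m$ points can be computed by a Las Vegas algorithm in $O(m^{2/3}n^{2/3}+(m+n)\log n)$ expected time.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:critical}, we may assume $\sqrt n\log^{3/2}n<m<n^2$. Set
\[
y=(n^2/m)^{2/3},\qquad z=y\log y,\qquad t=n/z,\qquad \mu=\lceil m/t^2\rceil .
\]
Then $1\le z\le n$, $\mu=O(\sqrt z\log^{3/2}z)$, and $n^2/y=m^{2/3}n^{2/3}$.

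Take a $(1/z)$-sample $R$ of $S$. Build the vertical decomposition of all of $\calA(R)$, with the list of segments crossing each trapezoid. It has $O(t^2)$ trapezoids in expectation, and randomized incremental construction~\cite{CS} takes $O(nt)=O(n^2/y)$ expected time. Sort and locate the points of $P$ in $O(m\log n)$ time. Cut each trapezoid $\Delta$ by vertical walls into at most $u(\Delta)=1+|P_\Delta|/\mu$ parts with at most $\mu$ points each.

The local problem of a part has at most $w=w(\Delta)$ segments and $\mu+1$ points. We apply Lemma~\ref{lem:critical} with $w+O(z)$ in place of $n$. This takes $O(\varphi(w))$ expected time, where $\varphi(w)=(w+z)\log(w+z)$. The same bound covers the share of this part in Lemma~\ref{lem:local}, which assembles $\calF(S)$. By Lemma~\ref{lem:sample}, the total expected time for all parts is
\[
O(z\log z)\cdot(t^2+m/\mu)=O(t^2z\log z)=O(n^2/y)=O(m^{2/3}n^{2/3}).\qedhere
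\]
\end{proof}

Wang~\cite{W26} showed that lines require $\Omega(m^{2/3}n^{2/3}+(m+n)\log n)$ time in the algebraic decision tree model, and his arguments apply unchanged to long segments. They also apply to Las Vegas algorithms. The first term is a bound on the output size. The second comes from counting connected components~\cite{BO}, which bounds the average depth of a tree as well as its height. Hence Theorem~\ref{thm:main} is optimal.

\end{document}
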